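\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title[Four dimensional singularity models]{Singularity models of four dimensional
Ricci flow have finite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20}
\keywords{Ricci flow, shrinking soliton, orbifold, finite topological type}

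\begin{abstract}
Let $(X,g,f)$ be a complete four dimensional gradient shrinking Ricci soliton.
Without any assumption on its curvature, we prove that $|\Rm|\le f^{1-\alpha}$ outside
a compact set, for some $\alpha>0$. Hence the critical set of $f$ is compact, and $X$ is
the interior of a compact manifold with boundary. The same holds for the orbifold
solitons which arise as tangent flows at singularities of Ricci flows on closed
oriented four manifolds. In particular, each of these has only finitely many
orbifold points.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the spaces on which singularities of four dimensional Ricci flow
are modelled. If the scalar curvature of a closed four dimensional flow stays bounded
up to a finite time, then by work of Simon \cite{Si} and Bamler--Zhang \cite{BZ} the flow
converges to an orbifold with finitely many singular points. A recent preprint
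\cite{OA1} shows that such a flow in fact extends smoothly; this fails in high
dimensions \cite{OA2}. It remains to describe the singularities at which the scalar
curvature is unbounded.

Bamler \cite{Ba3} proved that every finite time singularity in dimension four is
modelled on a gradient shrinking soliton $(X,g,f)$, where $X$ is an orbifold with
isolated singular points. The model is usually noncompact, and its curvature is not
known to be bounded. To our knowledge it has been open whether it has finitely many
singular points and whether it has finite topology. The second question has been open
even for smooth $X$.

Normalise the potential by $R+|\nabla f|^2=f$, so that $f$ grows quadratically.
We prove the following, with no curvature or K\"ahler assumption.

\smallskip\noindent
(i) {\bf Subquadratic growth of the curvature.}\\
On every complete four dimensional gradient shrinking soliton there is an $\alpha>0$
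such that $|\Rm|\le f^{1-\alpha}$ outside a compact set (Theorem \ref{main}).

\smallskip\noindent
(ii) {\bf Finite topological type.}\\
At a critical point of $f$ one has $R=f$. So by (i) the critical set is compact, and the
soliton is diffeomorphic to the interior of a compact manifold with boundary
(Corollary \ref{cor}). This is the four dimensional case of the finite topological type
conjecture, for which see \cite{FMZ}.

\smallskip\noindent
(iii) {\bf Finitely many orbifold points in every singularity model.}\\
Statements (i) and (ii) also hold for every tangent flow at a finite time singularity
of a Ricci flow on a closed oriented four manifold. Such a tangent flow has only finitely
many orbifold points (Corollary \ref{cor}).

\smallskip
We do not prove that the curvature is bounded, and our $\alpha$ depends on the soliton.

Here is the idea of the proof. The soliton generates a Ricci flow for $t<0$. Points far
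out in $X$ with very large curvature accumulate on a ray which becomes singular at
$t=0$. The difficult case is that the flow near this ray looks like $S^2\times\R^2$.
The sphere over $x\in\R^2$ then disappears at some time depending on $x$, and critical
points of $f$ correspond roughly to critical points of this time in the direction
transverse to the ray. They could accumulate if it vanished to infinite order without
vanishing identically.

To exclude this we continue the metric to complex values of $x$. We then represent the
disappearance time by a holomorphic function, up to an exponentially small error
(Section \ref{sec:analytic}). Either a whole neighbourhood of the ray collapses at
$t=0$, or the disappearance time vanishes to finite order
(Sections \ref{sec:order} and \ref{sec:ray}). In the second case its gradient next to the
ray is a lower bound for the curvature scale (Section \ref{sec:next}).

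\section{Setup, background, previous results and notation}

We say that $(X,g,f)$ satisfies the {\it basic assumptions} if the following hold.
\begin{itemize}
\item[(a)] $(X,g)$ is a complete, connected, noncompact four dimensional Riemannian
orbifold with isolated singular points. Its regular part is oriented.
\item[(b)] $\Ric+\nabla^2f=\frac12g$ and $R+|\nabla f|^2=f$.
\item[(c)] Either $X$ is a manifold, or $(X,g)$ is the time $-1$ slice of a tangent flow,
in the sense of \cite{Ba3}, at a finite singular time of a Ricci flow on a closed oriented
four manifold.
\end{itemize}
Then $R\ge0$ and $f$ is proper \cite{Ch,CZ,Ba3}.

\begin{theo}\label{main}
Under the basic assumptions there are $\alpha>0$ and $Q<\infty$ such that $\{f\ge Q\}$
contains no singular point, and $|\Rm|\le f^{1-\alpha}$ on this set.
\end{theo}

\begin{coro}\label{cor}
Let $X$ be a complete four dimensional gradient shrinking soliton, or the time $-1$ slice
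of a tangent flow as in {\rm(c)}. Then $X$ has finitely many singular points, and is
diffeomorphic to the interior of a compact orbifold with smooth boundary.
\end{coro}

\begin{proof}
We may assume that $X$ is noncompact. The estimate of Theorem \ref{main} also holds on
a non-orientable manifold, since it holds on the double cover. It gives
$|\nabla f|^2=f-R>0$ on $\{f\ge Q\}$ for large $Q$. The flow of $\nabla f/|\nabla f|^2$
identifies this set with $\{f=Q\}\times[Q,\infty)$. The set $\{f\le Q\}$ is compact, so it
contains finitely many singular points.
\end{proof}

Fang--Man--Zhang \cite{FMZ} proved finite topological type in every dimension when the
scalar curvature is bounded. In dimension four, Munteanu--Wang \cite{MW1,MW2} showed that
bounded scalar curvature implies bounded curvature, and studied the ends in that case.
Chow--Freedman--Shin--Zhang \cite{CFSZ} proved that the curvature of a smooth four
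dimensional shrinking singularity model grows at most quadratically. Quadratic growth is
exactly the rate which does not exclude critical points of $f$. For K\"ahler surfaces,
Li--Wang \cite{LW3} proved that the curvature is bounded. Splitting at infinity, which we
use in Lemma \ref{split}, appears in various forms in \cite{Na,MW2,LW3,BB}. For recent work
on cylindrical singularities see \cite{FL,BL}; we do not use it.

Several of our analytic tools are adapted from elsewhere. Analyticity is obtained by
Angenent's parameter trick \cite{An}, on domains like those known for the heat
equation \cite{SW}. Lemma \ref{model} is a Lyapunov--Perron iteration, stopped after finitely
many steps as in Neishtadt's method \cite{Ne}. The alternative in Section \ref{sec:ray} is
suggested by space-like unique continuation for parabolic equations \cite{AV}. Neck
profiles of finite order occur in the degenerate neckpinches of \cite{AIK}.

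\subsection*{The flow of the soliton}
Let $\Psi_a$ be the flow of $\nabla f$. For $t<0$ put
\[
g(t)=|t|\,\Psi_{-\log|t|}^*g,\qquad F(\cdot,t)=|t|\,f\circ\Psi_{-\log|t|}.
\]
Then $g(t)$ is a Ricci flow, the $g(t)$-gradient of $F$ generates $\Psi_a$, and
\begin{gather}
\Psi_a^*g(t)=e^ag(e^{-a}t),\label{selfsim}\\
\nabla^2F=\tfrac12g-|t|\Ric,\qquad |\nabla F|^2=F-t^2R,\qquad \partial_tF=-|t|R.\label{Feq}
\end{gather}
In particular $(\partial_t-\Delta)F=-2$.

A {\it point} is a pair $y=(x,t(y))$ with $x$ regular and $t(y)<0$. Its {\it worldline}
is $t\mapsto(x,t)$. Its {\it curvature radius} $r(y)$ is the supremum of all $r$ such that
the ball $B_{t(y)}(x,r)$ is regular and $|\Rm|\le r^{-2}$ on it.

We use the following results. For closed flows and their limits they are due to
Perelman and Bamler \cite{Pe,Ba1,Ba2,Ba3}. They apply in the second case of (c), because
rescalings of a tangent flow are limits of closed flows with a uniform entropy bound.
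For smooth solitons they were proved without curvature assumptions by Li--Wang
\cite{LW1,LW2}.

\begin{itemize}
\item[(H1)] The conjugate heat kernel measures $\nu_{y;s}$, $s<t(y)$, are probability
measures. They satisfy $\frac d{ds}\int\eta\,d\nu_{y;s}=\int(\partial_s-\Delta)\eta\,d\nu_{y;s}$
for smooth compactly supported $\eta$, and $\int R\,d\nu_{y;s}\le 2/(t(y)-s)$.
The $W_1$-distance between $\nu_{y;s}$ and $\nu_{y';s}$ is nondecreasing in $s$.
At each time $s$ there is a {\it centre} of $y$, that is, a regular point $q$ with
$\int d_s^2(q,\cdot)\,d\nu_{y;s}\le H(t(y)-s)$. Here $H$ is a universal constant.
\item[(H2)] The pointed Nash entropy $\NN_y(\rho)$ of $\nu_{y;t(y)-\rho^2}$ is nonpositive,
nonincreasing in $\rho$, and bounded below independently of $y$ and $\rho$.
There is an $\ep_*>0$ such that $\NN_y(\rho)\ge-\ep_*$ implies $r(y)\ge\ep_*\rho$.
\item[(H3)] Call the scales $\rho_j$ {\it self-similar} for the points $y_j$ if
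$\NN_{y_j}(\rho_j/A)-\NN_{y_j}(A\rho_j)\to0$ for every $A$. In this case the rescaled
flows $\rho_j^{-2}g(t(y_j)+\rho_j^2t)$, with the measures $\nu_{y_j}$, subconverge to the
flow of a shrinking soliton on a complete orbifold with isolated singular points.
The convergence is smooth on the regular part, and $\NN_{y_j}(\rho_j)$ tends to the entropy
of this soliton.
\item[(H4)] There is a $c>0$ such that, for $r=c\,r(y)$, the ball $B_{t(y)}(x,r)$ has volume
at least $cr^4$, and $|\Rm|\le r^{-2}$ on it at all times $t<0$ with $|t-t(y)|\le r^2$.
\end{itemize}

\subsection*{Notation}
$\Sigma$ is the two-sphere, and $\gamma$ is the round metric on it with $\Ric=\gamma/2$.
$B_\rho\subset\R^2$ and $\BB_\rho\subset\C^2$ are the open balls of radius $\rho$ about $0$.
For $\Omega\subset\C^2$, $\Omega^{[d]}$ is the set of points at distance more than $d$ from
the complement of $\Omega$. We pass to subsequences without changing notation.

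A point $q$ is the centre of a {\it $\delta$-neck at scale $\rho$} at time $t$ if there is a
local diffeomorphism $\Phi$ of $\Sigma\times B_{1/\delta}$ into the regular part of $X$,
with $q\in\Phi(\Sigma\times\{0\})$, such that $\rho^{-2}\Phi^*g(t)$ is $\delta$-close to
$\gamma+|dx|^2$ in $C^{[1/\delta]}$. We do not require $\Phi$ to be injective.
A {\it $\delta$-round neck} is defined in the same way by an embedding, with the time $-1$
slice of the shrinking $S^3\times\R$ as the model.

\section{Blow-ups far out in the soliton}

A sequence of points $y_j$ is {\it far} if $F(y_j)\to1$ and $t(y_j)\to0$. Scales $\rho_j$ are
in the {\it splitting range} if $\rho_j\to0$ and $|t(y_j)|/\rho_j\to0$. Put
\[
N_c=\log(2/e),\qquad N_s=\log(2\sqrt\pi\,e^{-3/2}).
\]
These are the entropies of $S^2\times\R^2$ and $S^3\times\R$ \cite{CHI}. They satisfy
$N_s-\log2<N_c<N_s<0$.

\begin{lemma}\label{split}
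{\rm(a)} If $q$ is a centre of $y$ at time $s$, then
$|\sqrt{F(q,s)}-\sqrt{F(y)}|\le C\sqrt{t(y)-s}$.

{\rm(b)} Let $y_j$ be far and let $\rho_j$ be in the splitting range. Consider a smooth limit of the
rescaled flows, on a region at bounded distance from the centres of $y_j$. There the
functions $(F-F(y_j))/\rho_j$ subconverge to a function $h$ with parallel unit gradient.

{\rm(c)} If the $\rho_j$ are also self-similar, the limit in {\rm(H3)} is one of
\[
\R^4,\qquad (S^3/\Gamma)\times\R,\qquad S^2\times\R^2,\qquad (S^2\times_{\mathbb Z_2}\R)\times\R .
\]
The entropies are $0$, $N_s-\log|\Gamma|$, $N_c$ and $N_c-\log 2$, so the entropy determines
which of the four types occurs. The convergence is smooth in the pointed sense, based at the
centres.
\end{lemma}

\begin{proof}
Apply (H1) to $a\,\eta(F/a)$, where $\eta(v)=v$ near $0$ and $\eta$ is constant for $v\ge2$.
Letting $a\to\infty$ and using $|\nabla F|^2\le F$, we get
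$\int F\,d\nu_{y;s}=F(y)+2(t(y)-s)$. Since $\sqrt F$ is $\frac12$-Lipschitz, (a) follows.

By (a), the functions in (b) are locally bounded. By \eqref{Feq}, in the rescaled metrics
their gradients have length tending to $1$. Their Hessians and time derivatives are
$O(\rho_j+|t|/\rho_j)$, which tends to $0$. This proves (b).

The group at an isolated singular point fixes no nonzero vector. So the limit in (c) is
smooth, and is the product of $\R$ with an orientable three dimensional shrinking soliton.
These are classified in \cite{CCZ}.
\end{proof}

We often use the following consequence of (H2). Given $y_j$ and $\rho_j$, we may assume that
$\NN_{y_j}(\theta\rho_j)$ converges for every $\theta>0$. Then the scales $\theta_j\rho_j$ are
self-similar whenever $\theta_j\to0$ slowly enough.

\begin{lemma}\label{track}
For every $K$ there is an $A$ with the following property. Let
$s_1<s_2\le t(y)\le s_1+K\rho^2$, and let $q_1,q_2$ be centres of $y$ at times $s_1,s_2$, with
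$q_2=y$ if $s_2=t(y)$. Suppose that, for $i=1$ or for $i=2$, the ball $B_{s_i}(q_i,A\rho)$ is
regular and $|\Rm|\le K\rho^{-2}$ on it throughout $[s_1,s_2]$. Then
$d_{s_i}(q_1,q_2)\le A\rho$.
\end{lemma}

\begin{proof}
Let $\rho=1$. Choose a time independent cut-off $\eta$, equal to $1$ on $B_{s_i}(q_i,A/4)$ and
supported in $B_{s_i}(q_i,A/2)$, with $|\nabla\eta|+|\nabla^2\eta|\le C(K)/A$ at time $s_i$.
By Shi's estimate \cite{Sh}, $|\nabla\Ric|$ is integrable in time on its support. Hence
$|\Delta\eta|\le C(K)/A$ throughout $[s_1,s_2]$.

By (H1), $\int\eta\,d\nu_{y;s}\ge3/4$ at both times if $A$ is large. The ball of radius
$2\sqrt{HK}$ about the other centre also has measure at least $3/4$. So it meets the support
of $\eta$.
\end{proof}

\begin{lemma}\label{capture}
Let $q_j$ be a centre of $y_j$ at a time $t_j'\ge t(y_j)-C\rho_j^2$. Rescale by $\rho_j$, move
$t'_j$ to $0$, and suppose that the rescaled time of $y_j$ tends to $s_y$. Let $(Z,g_Z(s))$,
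$0\le s<s_+$, be a complete flow with bounded curvature on compact time intervals and with
$\inf R\to\infty$ as $s\to s_+$. Suppose that for each $s<s_+$ the flows based at $q_j$ converge
smoothly to $Z$ on the part of $[0,s]$ up to the time of $y_j$.
Then $s_y\le s_+$. If $r(y_j)=o(\rho_j)$, then $s_y=s_+$.
\end{lemma}

\begin{proof}
Suppose that $s_y>s_+$. By Lemma \ref{track}, at each time $s<s_+$ at least half of
$\nu_{y_j;s}$ lies in the region of convergence. For $s$ near $s_+$ this contradicts the bound
for $\int R\,d\nu$ in (H1). If $s_y<s_+$, then Lemma \ref{track} puts $y_j$ itself in the
region of convergence, so $r(y_j)\ge c\rho_j$.
\end{proof}

\begin{lemma}\label{persist}
For every $\theta<1$ and $\eta>0$ there is a $\delta>0$ with the following property. If $\Phi$ is
a $\delta$-neck at scale $\rho$ at time $t$, then on $\Sigma\times B_{1/\eta}$ the metrics
$\rho^{-2}\Phi^*g(t+\rho^2s)$ are $\eta$-close in $C^{[1/\eta]}$ to $(1-s)\gamma+|dx|^2$, for all
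$s\in[0,\theta]$ with $t+\rho^2s<0$.
\end{lemma}

\begin{proof}
Consider a sequence with $\delta\to0$. By (H4) and Shi's estimates, the pulled back flows
subconverge for a definite time to a complete flow with bounded curvature which starts at the
cylinder. By uniqueness \cite{ChZ} it is the shrinking cylinder. Finitely many repetitions
reach time $\theta$.
\end{proof}

\begin{lemma}\label{round}
There is a $\delta_1>0$ with the following property. Let $y_j$ be far and let $\rho_j$ be in the
splitting range. Suppose that a centre of $y_j$ at time $t(y_j)-\rho_j^2$ is the centre of a
$\delta_1$-round neck at scale $\rho_j$. Then the flows $\rho_j^{-2}g(t(y_j)+\rho_j^2s)$, based
there, subconverge smoothly on an interval $(s_-,s_+)\ni-1$ to $Y\times\R$, where $Y$ is a closed
three dimensional Ricci flow. Moreover:
\begin{itemize}
\item[(i)] $s_+\in[0,1]$ and $\min_YR\to\infty$ as $s\to s_+$. If $r(y_j)=o(\rho_j)$, then $s_+=0$.
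\item[(ii)] Either $s_-=-\infty$, or the curvature of $Y$ is unbounded as $s\searrow s_-$.
\item[(iii)] At each time in $(s_-,0)$ the centres of $y_j$ stay at bounded distance from the base points.
\end{itemize}
\end{lemma}

\begin{proof}
By (H4) the flows subconverge smoothly on the neck. In the limit $\Ric(\nabla h)=0$, so $\nabla h$
is close to the axis. Hence the level set of $h$ through the base point is a closed, nearly
round three-sphere $Y$.

For $a=O(\rho_j)$, the change of time in \eqref{selfsim} is $o(\rho_j^2)$. So $\Psi_a$ carries the
curvature bounds near $Y$ to all its translates, and the limit at time $-1$ is the complete
manifold $Y\times\R$. By (H4), the convergence extends forwards and backwards in time as long as the
curvature of the limit stays bounded. The limit remains a product by Lemma \ref{split}(b).

By Hamilton's theorem \cite{Ha}, $Y$ shrinks to a round point, at a time close to $0$ if $\delta_1$
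is small. The remaining statements follow from Lemmas \ref{track} and \ref{capture}.
\end{proof}

\section{Analytic necks}\label{sec:analytic}

\subsection*{The gauge}
Let $\bar\Gamma$ be the connection of $\gamma+|dx|^2$, and let $d_\Sigma$ be the part of the
differential along $\Sigma$. For a metric $g$ on $\Sigma\times B_L$ define the vector field
\[
W(g)^k=g^{pq}(\Gamma(g)-\bar\Gamma)^k_{pq}+g^{kp}\big(d_\Sigma\log\det{}_\gamma(g|_{T\Sigma})\big)_p .
\]
The first term is DeTurck's. The second damps the conformal vector fields of $\Sigma$.

A {\it neck chart} is a family of local diffeomorphisms $\Phi_t$ of $\Sigma\times B_L$ into the
regular part of $X$ with $\partial_t\Phi_t=d\Phi_t(W(g_t))$, where $g_t=\Phi_t^*g(t)$. Thus
\begin{equation}\label{deturck}
\partial_tg_t=-2\Ric(g_t)+\mathrm{Lie}_{W(g_t)}g_t .
\end{equation}
This notion is invariant under affine changes of $x\in\R^2$. We allow $L$ to decrease at
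discrete times.

Fix a {\it reference time} $T\le0$, and put $\tau=T-t$ and $s=-\log\tau$. We rescale so that the time
currently under discussion has $\tau=1$, that is, $s=0$. Define $U=(a,b,c)$ by
\[
g_t=(\delta_{ik}+a_{ik})\,dx^idx^k+2\sqrt\tau\,dx^i\,b_i+\tau(\gamma+c),
\]
where the $b_i$ are one-forms and $c$ is a symmetric two-tensor along $\Sigma$.

By scale invariance, \eqref{deturck} expresses $\partial_sU$ as a function of the two-jet of $U$ with
respect to $(\nabla^\Sigma,\sqrt\tau\,\partial_x)$. This function does not depend on $x$ or $s$, and
it is holomorphic near the zero jet. With $\Delta=\Delta_\gamma+\tau\Delta_x$ the rough Laplacian, its
linearisation is
\begin{equation}\label{lin}
\begin{aligned}
\partial_sa&=\Delta a,\qquad\quad \partial_sb_i=\Delta b_i+\sqrt\tau\,\partial_{x^i}d_\Sigma\tr c,\\
\partial_sc&=\Delta c+(\tr c)\gamma-c+2\nabla_\Sigma^2\tr c .
\end{aligned}
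\end{equation}
This system is triangular: first solve a scalar parabolic equation for $\tr c$, and then heat
equations for the other components. So Schauder estimates hold for it.

Let $\LL$ be the operator on $\Sigma$ obtained from \eqref{lin} by dropping all $x$-derivatives.
Write the full equation as
\begin{equation}\label{eq}
\partial_sU=\LL U+\QQ(U).
\end{equation}
Let $a_0$ and $u$ be the means of $a$ and $\frac12\tr c$ over $\Sigma$. Put
\[
U_0=(a_0,0,0),\qquad U_+=(0,0,u\gamma),\qquad U_-=U-U_0-U_+ .
\]
The operator $\LL$ preserves this decomposition, with $\LL U_0=0$ and $\LL U_+=U_+$.
The first nonzero eigenvalue of $-\Delta_\gamma$ on functions is $1$, and its first eigenvalue on
one-forms is $\frac12$. Also $\LL$ acts on $\tr c$ as $3\Delta_\gamma+1$. Hence the spectrum of $\LL$ on
the space of $U_-$ lies in $(-\infty,-\frac12]$.

For fixed $x$ and an integer $l$, let $\|U\|_l$ be the sum of the parabolic
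$C^{2,1/2}(\Sigma\times[l-1,l])$ norms of $U_0$, $U_+$ and $U_-$. Let $|\cdot|_l$ be the parabolic
$C^{0,1/2}$ norm on the same set. If $\partial_sV=\LL V+E$, then
\begin{equation}\label{duh}
\|V_-\|_l\le Ce^{-l/4}\|V_-(0)\|_{C^{2,1/2}}+C\sum_{i=1}^le^{-(l-i)/4}|E|_i ,
\end{equation}
while $V_0$ and $V_+$ solve ordinary differential equations.

\subsection*{Complex values of $x$}
For $\beta\in(0,\frac14)$, define the {\it lens}
\[
D_L=\bigcup_{x\in B_L}\big(x+\BB_{\beta(L-|x|)}\big)\subset\C^2 .
\]
It is convex, $D_L=L\,D_1$, $\BB_{\beta L}\subset D_L\subset\BB_L$, and
$D_{L-d/\beta}\subset D_L^{[d]}$. Holomorphic extensions in the variable $x$ take values in the Banach
spaces above, and we denote the complex variable by $z$. The next lemma is proved in Appendix
\ref{app}.

\begin{lemma}\label{hol}
There is a $\beta\in(0,\frac14)$ such that the following hold for every $\ep_1>0$.

{\rm(a)} There are $\ep_2\in(0,\ep_1)$ and $A$ with this property. Suppose that a neck chart is given on
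$\Sigma\times B_L$ for $s\in[-1,0]$, where $L>A$, and that $U$ extends holomorphically to $D_L$ with
$\|U\|_0\le\ep_2$. Then the chart continues on $\Sigma\times B_{L-A}$ for $s\in[0,1]$, and $U$ extends
holomorphically to $D_{L-A}$ with $\|U\|_1\le\ep_1$. During this time the $x$-coordinate of a worldline
changes by at most $1$.

{\rm(b)} For every $L$ there is a $\delta$ such that each $\delta$-neck at scale $\sqrt\tau$ at time $s=-2$
generates a neck chart on $\Sigma\times B_L$ for $s\in[-2,0]$. Its $U$ extends holomorphically to $D_L$
with $\|U\|_0\le\ep_1$.
\end{lemma}

Fix this $\beta$ and put $\kappa=\beta/2$. The remaining constants are chosen in this order.
\begin{itemize}
\item $\Lambda$, $\Theta$ and $c_0$ come from Lemma \ref{step}. They depend only on $\beta$.
\item $\vartheta=1/(400\log\Theta)$, and $\ep_1$ comes from Lemma \ref{model}.
\item $\ep_2$ and $A$ come from Lemma \ref{hol}(a), and $\ep=\ep_2/2$.
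\item $\om_0>0$ is sufficiently small in terms of all the above.
\end{itemize}

The metrics with $U_-=0$, $a_0$ constant and $u=\mathrm{const}\cdot e^s$ solve \eqref{deturck}. So the part
of $\QQ$ without $x$-derivatives vanishes when $U_-=0$. It also vanishes to second order at $U=0$.
The rest of $\QQ$ is controlled by Cauchy's estimates. Thus, if $U$ and $\tilde U$ are holomorphic with
$\|\cdot\|_l\le\ep_1$ on $z+\BB_n$, where $n\ge1$, then
\begin{align}
|\QQ(U)(z)|_l&\le C\ep_1\|U_-(z)\|_l+Ce^{-l/2}/n,\label{Q1}\\
|\QQ(U)(z)-\QQ(\tilde U)(z)|_l&\le C(\ep_1+1/n)\sup_{z+\BB_n}\|U-\tilde U\|_l .\label{Q2}
\end{align}

\begin{defi}
A {\it state} of radius $L$, centred at $q$, is a neck chart on $\Sigma\times B_L$ for $s\in[-1,0]$ such
that $q\in\Phi(\Sigma\times\{0\})$ at $s=0$, $a_0=0$ at $(x,s)=(0,0)$, and $U$ extends holomorphically
to $D_L$ with $\|U\|_0\le\ep$. Its {\it error} and its {\it profile} are
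\[
\om=L^{-1/4}+\sup_{D_L}\|U_-\|_0,\qquad \ph(w)=u(Lw,0)\quad(w\in D_1).
\]
We put $n=\lfloor L^{1/4}\rfloor$. A {\it continuation} on $\Omega\times[0,J]$, where $\Omega\subset D_L$,
is a solution of \eqref{eq}, holomorphic on $\Omega$, with the same values at $s=0$ and with
$\|U\|_l\le\ep_1$ for $1\le l\le J$.
\end{defi}

Near a real point $x=Lw$ with $|w|\le\kappa$, the metric of a state differs by $O(\om)$ from an exact
shrinking cylinder. This follows from Cauchy's estimates and \eqref{Q1}, and it holds in every $C^k$ by
interior estimates. Hence, at $s=0$,
\begin{equation}\label{scal}
\tau R=(1+\ph(w))^{-1}+O(\om).
\end{equation}
Also, this point is the centre of a $\delta$-neck at scale $\sqrt{\tau(1+\ph(w))}$, where $\delta\to0$ as
$\om\to0$.

In the next lemma, $U^*$ is an approximate solution which has the stable data of the state and collapses
everywhere at the reference time. The function $G$ measures how far the given flow is from doing the same.

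\begin{lemma}\label{model}
Suppose that $\ep_1$ is small in terms of $\vartheta$, and consider a state with sufficiently small error
$\om$. Below, $C$ is an absolute constant.

{\rm(a)} Every continuation on $\Omega\times[0,J]$ satisfies, on $\Omega^{[n]}$,
\[
\|U_-\|_l\le C\om e^{-l/8},\qquad \|U_0-U_0(0)\|_l+\|e^{-s}u-u(0)\|_l\le C\om .
\]

{\rm(b)} There is a $U^*$, holomorphic on $D_L^{[2n^2]}$ and defined for all $s\ge0$, with
$U_0^*(0)=U_0(0)$, $U^*_-(0)=U_-(0)$ and
\begin{gather*}
\|U^*_+\|_l+\|U^*_-\|_l\le C\om e^{-l/8},\qquad \|U^*_0-U_0(0)\|_l\le C\om,\\
|\partial_sU^*-\LL U^*-\QQ(U^*)|_l\le e^{l/2-n}.
\end{gather*}

{\rm(c)} Put $G=u(\cdot,0)-u^*(\cdot,0)$. For every continuation on $\Omega\times[0,J]$ with
$\Omega\subset D_L^{[2n^2]}$, we have on $\Omega^{[n^2]}$
\begin{align}
\|U-U^*\|_l&\le C_\vartheta\, e^{(1+\vartheta)l}\big(\sup\nolimits_\Omega|G|+e^{-n}\big),\label{fwd}\\
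|G|&\le C_\vartheta\big(e^{-(1-\vartheta)J}\sup\nolimits_\Omega|u-u^*|(\cdot,J)+e^{-n}\big).\label{bwd}
\end{align}
\end{lemma}

\begin{proof}
(a) Note that $1/n\le2\om$. By \eqref{duh} and \eqref{Q1}, the number $M=\max_le^{l/8}\|U_-\|_l$ satisfies
$M\le C\om+C\ep_1M$. So $M\le C\om$, and $|\QQ(U)|_l\le C\om e^{-l/8}$. Now integrate the equations for
$U_0$ and $e^{-s}u$.

(b) Put $V^0=0$. Let $V^{i+1}$ solve $\partial_sV^{i+1}=\LL V^{i+1}+\QQ(V^i)$ on $D_L^{[(i+1)n]}$, with the
prescribed values of $V_0$ and $V_-$ at $s=0$, and with
\[
V_+^{i+1}(s)=-\int_s^\infty e^{s-s'}\,\QQ(V^i)_+(s')\,ds' .
\]
Suppose that $\|V^i\|_l\le\ep_1$ and $\|V^i_-\|_l\le C_1\om e^{-l/8}$, where $C_1\ep_1\le1$. Then \eqref{Q1}
gives $|\QQ(V^i)|_l\le C\om e^{-l/8}$, with $C$ independent of $C_1$. So $V^{i+1}$ satisfies the first two
estimates in (b). This closes the induction if $C_1$ is a large absolute constant.

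Now measure $V^{i+1}-V^i$ in the norm $\sup_le^{-l/2}\|\cdot\|_l$. The rate $\frac12$ lies strictly between
the eigenvalues $0$ and $1$. So by \eqref{duh} and \eqref{Q2}, each step multiplies this norm by at most
$C(\ep_1+1/n)\le e^{-1}$. Take $U^*=V^{n+1}$. Its residual is $\QQ(V^n)-\QQ(V^{n+1})$, which has the stated
bound.

(c) The difference $V=U-U^*$ has $V_0(0)=V_-(0)=0$, and its unstable coefficient at $s=0$ is $G$. Let $M_i$
be the supremum of $e^{-(1+\vartheta)l}\|V\|_l$ over $l\le J$ and over $\Omega^{[in]}$. Integrating all
components forwards gives
\[
M_{i+1}\le C_\vartheta\big(\sup\nolimits_\Omega|G|+e^{-n}\big)+C_\vartheta(\ep_1+1/n)M_i .
\]
The last coefficient is at most $e^{-1}$, and $M_0\le1$. After $n$ steps we obtain \eqref{fwd}.

For \eqref{bwd}, use the weight $e^{-(1-\vartheta)l}$ instead, and integrate $V_+$ backwards from $s=J$.
The same recursion then holds with $\sup_\Omega|G|$ replaced by
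$e^{-(1-\vartheta)J}\sup_\Omega|u-u^*|(\cdot,J)$. Finally, $|G|\le C\|V\|_1$.
\end{proof}

We record three operations on states.

\smallskip\noindent{\bf Continuing.}
Let $L_1\le L$. Suppose that, for all $L'\le L_1$ and $l\le J$, every continuation on $D_{L'}\times[0,l]$
satisfies $\|U\|_l\le\ep_2$ on $D_{L'-Cn^2}$. Apply this bound and Lemma \ref{hol}(a) alternately. Then the
neck chart itself has a continuation on $D_{L_1-C'Jn^2}\times[0,J]$.

\smallskip\noindent{\bf Following a centre.}
There is a constant $C_0$ with the following property. Let $t(y)\le T$. Suppose that at $s=0$ a centre of $y$
has coordinate $x$, and that the chart is continued on $x+B_{2C_0}$. Then the later centres of $y$ have
coordinates in $x+B_{C_0}$. So does $y$ itself, if $t(y)$ lies in the time interval of the continuation.
Indeed, by Lemmas \ref{track} and \ref{hol}(a) the displacement during $[l,l+1]$ is at most $Ce^{-l/2}$.

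\smallskip\noindent{\bf Recentring.}
Suppose that the chart is continued on $D_{L_1}\times[0,J]$, where $L_1$ is at least a fixed multiple of $L$.
Let $q'$ have coordinate $x_*\in B_{C_0}$ at time $J$. The matrix $\theta=(1+a_0(x_*,J))^{1/2}$ is $1+O(\om)$,
by Lemma \ref{model}(a) and Cauchy's estimate. Take $e^{J/2}\theta(x-x_*)$ as the new coordinate, and rescale
so that $\tau=1$ at time $J$. For every $L_2\le(1-C\om)L_1$ this gives a state of radius $e^{J/2}L_2$ centred
at $q'$, provided that the resulting $U$ has norm at most $\ep$. The change of coordinates alters $U_0$ by
$O(\om)$, and it alters $U_-$ by a factor $1+O(\om)$.

\section{Profiles of finite order}\label{sec:order}

Expand a profile into homogeneous polynomials, $\ph=\sum\ph_k$, and put $|\ph_k|=\sup_{\BB_1}|\ph_k|$.
For $\rho\le\kappa$ let
\[
M(\ph,\rho)=\max_k|\ph_k|\rho^k,
\]
and, if $\ph\ne0$, let $\ind(\ph,\rho)$ be the largest $k$ at which the maximum is attained. It is
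nondecreasing in $\rho$. We omit $\rho$ when $\rho=\kappa$. We have
\begin{equation}\label{cauchy}
|\ph_k|(2\kappa)^k\le\ep,\qquad \sup_{\BB_{\rho/2}}|\ph|\le2M(\ph,\rho).
\end{equation}

\begin{defi}
Let $K\ge2$. A state is {\it $K$-admissible} if
\[
\ind\ph\le K,\qquad M(\ph)\ge\ep\Theta^{-K},\qquad \om\le\min(\om_0,\ep\Theta^{-2K-1}).
\]
We take $\om_0\le\ep\Theta^{-5}$.
\end{defi}

\begin{lemma}\label{step}
There are $\Lambda,\Theta,c_0$, depending only on $\beta$, with the following property. Consider a
$K$-admissible state with $|\ph(0)|\le\ep/\Lambda$, and put $k=\ind(\ph,4/\Lambda)\le\ind\ph$. Then the chart
has a continuation on $D_{3L/(2\Lambda)}\times[0,J]$, for an integer $J$ with $2\le J\le2K\log\Theta$.
Recentring gives a state of radius $L'=e^{J/2}L/\Lambda$, and the following hold.
\begin{itemize}
\item[(i)] $\ph'(w)=e^J\big(\ph(w/\Lambda)+O(\om)\big)$ on $D_1$. Moreover $\ind\ph'\le k$ and
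$M(\ph')\ge c_0(\kappa/4)^k\ep\ge\ep\Theta^{-\max(k,2)}$.
\item[(ii)] $\om'\le\om/4+(L')^{-1/4}$ and $\sup|a_0'|\le\frac12\sup|a_0|+C\om$.
\item[(iii)] If $k\ge3$, then $\om'\le\om/2$.
\item[(iv)] If $\ind\ph\le1$ and $M(\ph)\ge c_0\kappa\ep/4$, then $L'\le L/2$.
\end{itemize}
\end{lemma}

\begin{proof}
We take $\Lambda$ large, and then $\Theta\ge4\Lambda/\kappa$ large. Put $M_1=M(\ph,4/\Lambda)$. Admissibility,
\eqref{cauchy} and the bound for $\ph(0)$ give
\begin{equation}\label{M1}
\ep(\Lambda\Theta)^{-K}\le M_1\le\frac{2\ep}{\kappa\Lambda},\qquad \om\le\Theta^{-1}(\kappa/4)^KM_1 .
\end{equation}
Let $J$ be the largest integer with $C_1e^JM_1\le\ep$, where $C_1$ is a large absolute constant. Then
\[
\frac{\kappa\Lambda}{2eC_1}\le e^J\le\Theta^{2K}\le1/\om\le L^{1/4}.
\]

On $\BB_{2L/\Lambda}$ we have $|u(\cdot,0)|\le2M_1$. By the Schwarz lemma we also have
$|a_0(\cdot,0)|\le C(\beta)\Lambda^{-1}\sup|a_0|$ there. So Lemma \ref{model}(a) bounds each of $\|U_+\|_l$,
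$\|U_0\|_l$ and $\|U_-\|_l$ by $\ep/4$, for $l\le J$. The loss $CJn^2\le C\sqrt L\log L$ is negligible compared
with $L/\Lambda$. Hence we may continue and recentre as claimed.

Lemma \ref{model}(a) also gives the formula for $\ph'$, since recentring changes the argument of $\ph$ by
$O(\om)$. It gives (ii) as well, since $Ce^{-J/8}\le1/4$ for large $\Lambda$.

Put $M_2=e^JM_1(\kappa/4)^k$. For the function $e^J\ph(\cdot/\Lambda)$ at radius $\kappa$, the term of degree $k$
has size $M_2$, and each term of higher degree has size at most $M_2/4$. The error changes each term by at most
$Ce^J\om$. By \eqref{M1} this is at most $M_2/10$. So (i) holds with $c_0=1/(2eC_1)$.

If $k\ge3$, then $M_1\le\ep(2/\kappa\Lambda)^3$ by \eqref{cauchy}. So $L'\ge c(\beta)\Lambda^{1/2}L\ge4^4L$, and (iii)
follows. In (iv) we have $M_1\ge c_0\ep/\Lambda$, so $L'\le C\Lambda^{-1/2}L\le L/2$.
\end{proof}

When $k\ge3$, the new state is again $K$-admissible. When $k\le2$, it satisfies
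\begin{equation}\label{low}
\ind\ph'\le2,\qquad M(\ph')\ge c_0(\kappa/4)^2\ep,\qquad \om'\le2\Lambda^{1/4}\om_0 ,
\end{equation}
and it is $2$-admissible as soon as $\om'\le\om_0$. The next lemma controls $\om'$ in this case.

\begin{lemma}\label{visible}
There is a $\delta_0>0$ with the following property. If a state satisfies \eqref{low} and its centre is the centre of a
$\delta$-neck at scale $\sqrt\tau$, with $\delta\le\delta_0$, then $L'\ge1/\delta$.
\end{lemma}

\begin{proof}
By Montel's theorem there is a real $w$, $|w|\le\kappa$, with $|\ph'(w)|\ge c(\beta)\ep$. If $\om_0$ is small, then by
\eqref{scal} we have $|\tau R-1|\ge c(\beta)\ep/2$ at the corresponding point. This point lies within distance $L'/2$ of
the centre. For small $\delta$ it cannot lie in the $\delta$-neck.
\end{proof}

\section{Behaviour of the flow along a singular ray}\label{sec:ray}

We now begin the proof of Theorem \ref{main}. Suppose that $r\ge|t|^{1-\alpha/2}$ at all points with $F=1$ and $t$
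near $0$. By \eqref{selfsim}, this says that $r\ge f^{-(1-\alpha)/2}$ at time $-1$ wherever $f$ is large. Since $r$
tends to zero near a singular point, this is the assertion of the theorem. So assume, for a contradiction, that
there are points $p_j$ with
\begin{equation}\label{bad}
F(p_j)=1,\qquad t_j:=t(p_j)\to0,\qquad r(p_j)\le|t_j|^{1-1/j}.
\end{equation}
In particular $r(p_j)=o(|t_j|^{1/2})$.

Let $q_j(t)$ be centres of $p_j$, and let $\mathcal T=\{-e^{-s}:s\in\mathbb N\}$. By Lemma \ref{split}(a) and the
properness of $F$, we may assume that $q_j(t)\to q(t)$ for each $t\in\mathcal T$. Then
\begin{equation}\label{Fcentre}
F(q_j(t),t)=1+O(|t|^{1/2}),\qquad F(q(t),t)=1+O(|t|^{1/2}).
\end{equation}
We may also assume that $E=\lim_{\rho\to0}\lim_j\NN_{p_j}(\rho)$ exists.

Take any sequence of times $t\to0$ in $\mathcal T$, and let $j$ tend to infinity sufficiently fast along it. The scales
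$|t|^{1/2}$ are then self-similar for $p_j$. So the flows rescaled at $(q(t),t)$ subconverge to a soliton from Lemma
\ref{split}(c), with entropy $E$ and singular time $0$.

\begin{lemma}\label{isneck}
The point $q(t)$ is the centre of a $\delta(t)$-neck at scale $|t|^{1/2}$, where $\delta(t)\to0$ as $t\to0$ in $\mathcal T$.
\end{lemma}

\begin{proof}
By (H2), $E<0$. It remains to exclude the models $(S^3/\Gamma)\times\R$. Suppose that they occur. Then the cross-section at
$q(t)$ has diameter $O(|t|^{1/2})$, and $F$ is almost the axial coordinate. So by \eqref{Fcentre} there is a $C_1$ with the
following property: for each $A'$, and for $t$ near $0$, the inequality $d_t(q_j(t),q(t))\le A'|t|^{1/2}$ implies
$d_t(q_j(t),q(t))\le C_1|t|^{1/2}$.

The second inequality holds at a fixed late time for all large $j$. By Lemma \ref{track}, if it holds at time $t$, then the
first holds at time $t/e$ with a fixed $A'$. So it holds at all later times in $\mathcal T$ before $t_j$. One more
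application of Lemma \ref{track} gives $r(p_j)\ge c|t_j|^{1/2}$. This contradicts \eqref{bad}.
\end{proof}

In the rest of this section the reference time is $T=0$. The points $q(t)$ can be followed through neck charts in the same
way as centres, since they are limits of centres.

\begin{prop}\label{dich}
There are arbitrarily late times $t\in\mathcal T$ at which there is a state centred at $q(t)$ which is $K$-admissible for
some $K$.
\end{prop}

\begin{proof}
For a state put $\hat\om=\om+\sup\|U_+\|_0$. By Lemmas \ref{isneck} and \ref{hol}(b), we can start at a late time from a state
centred at $q(t)$ for which $\hat\om$ and $\sup\|U_0\|_0$ are as small as we wish.

Given such a state, let $G$ be the function in Lemma \ref{model}(c), so that $|G|\le C\hat\om\le1$. For $\rho\le\kappa$ put
$S(\rho)=\sup_{\BB_{\rho L}}|G|$. Fix a small $b>0$, depending on $\beta$ and $\vartheta$, and put $b'=\kappa b/16$.
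Hadamard's three circles theorem, applied with the radii $b'/2<b<\kappa$, gives
\begin{equation}\label{had}
S(b'/2)\ge S(b)^{1+\vartheta}
\end{equation}
if $b$ is small enough. There are two cases.

\smallskip\noindent{\bf Case 1: $S(b)>e^{-\sqrt n}$.}
Write $S(b)=e^{-Q}$. Then $Q\le\sqrt n$, and $Q$ is large because $\hat\om$ is small. Put
$J=\lfloor(1-2\vartheta)Q\rfloor$. For continuations on subdomains of $D_{bL}$, the right hand side of \eqref{fwd} is at most
$Ce^{-\vartheta Q}$. Since $Jn^2=o(L)$, the chart has a continuation on $D_{bL/2}\times[0,J]$.

Apply \eqref{bwd} on $\BB_{b'L}$ and use \eqref{had}. We obtain
\[
\sup_{\BB_{b'L}}|u-u^*|(\cdot,J)\ge c\,e^{(1-\vartheta)J-(1+\vartheta)Q}\ge c\,e^{-4\vartheta Q}.
\]
Since $|u^*(\cdot,J)|\le Ce^{-J/8}$, it follows that $\sup_{\BB_{b'L}}|u(\cdot,J)|\ge e^{-5\vartheta Q}$.

Recentre at $q$ with $L_2=bL/4$. The ball $\BB_{b'L}$ is mapped into $\{|w|\le\kappa/2\}$. So by \eqref{cauchy},
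\[
M(\ph')\ge\tfrac12e^{-5\vartheta Q},\qquad \ind\ph'\le K:=\lceil8\vartheta Q\rceil .
\]
In particular $M(\ph')\ge\ep\Theta^{-K}$. Finally $\om'\le Ce^{-J/8}\le Ce^{-Q/9}$, whereas
$\Theta^{2K+1}\le\Theta^3e^{Q/25}$. So the new state is $K$-admissible, and we are done.

\smallskip\noindent{\bf Case 2: $S(b)\le e^{-\sqrt n}$.}
Let $0<\eta\le\frac12$ with $\eta L\ge Cn^2$. By convexity, every point of $D_{(1-\eta)L}$ is joined to $\BB_{bL}$ by a chain of
$O(\log(1/\eta))$ overlapping balls, whose doubles lie in $D_{(1-\eta/2)L}$. Apply the three circles theorem along the chain.
This gives $|G|\le\exp(-\eta^d\sqrt n)$ on $D_{(1-\eta)L}$, for some $d=d(\beta,b)\ge1$.

Take $\eta=n^{-1/(4d)}$ and $J=\lfloor n^{1/4}/4\rfloor$. Then $|G|\le\exp(-n^{1/4})$ on $D_{(1-\eta)L}$, and the right hand side of
\eqref{fwd} is at most $C\exp(-n^{1/4}/2)$. Since $Jn^2=o(\eta L)$, the chart has a continuation on $D_{(1-2\eta)L}\times[0,J]$.
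Recentre at $q$. By Lemma \ref{model}(b), the new state satisfies
\[
L'=(1-3\eta-C\om)e^{J/2}L\ge2L,\qquad \hat\om'\le\hat\om/2,\qquad \sup\|U_0'\|_0\le\sup\|U_0\|_0+C\hat\om .
\]
So we can repeat the argument with the new state.

\smallskip
Suppose that Case 2 occurs forever. Then $\eta$ and $\om$ decrease geometrically, and their sums are as small as we wish.
Let $\xi L$ be the coordinate of $q_j$ in one of these states. In the next state,
\[
|\xi'|\le(1+C\eta+C\om)(|\xi|+C/L).
\]
For large $j$ we have $|\xi|\le1/10$ in the first state. Hence $|\xi|\le1/2$ in all states up to time $t_j$. So $p_j$ lies well
inside a neck chart, and $r(p_j)\ge c|t_j|^{1/2}$. This contradicts \eqref{bad}.
\end{proof}

Start from a state given by Proposition \ref{dich}, at a sufficiently late time, and apply Lemma \ref{step} repeatedly. Each time,
recentre at $q$. The hypothesis $|\ph(0)|\le\ep/\Lambda$ holds by \eqref{scal} and Lemma \ref{isneck}. By Lemmas \ref{step} and
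\ref{visible}, each step gives
\[
\om'\le\om/2\qquad\text{or}\qquad \om'\le\om/4+\delta(t')^{1/4},
\]
where $t'$ is the time of the new state. The new state is $K$-admissible in the first case and $2$-admissible in the second.
So the process never stops, and the errors tend to zero. Denote the $i$th state by $(\hat t_i,L_i,\ph^i)$, and let
$\ell_i=L_i|\hat t_i|^{1/2}$ be its radius before rescaling.

\begin{prop}\label{order}
There are an integer $k\ge1$ and a number $\alpha_1\in(0,1)$ such that $\ell_i\le C|\hat t_i|^{\alpha_1}$, and such that every
sequence $i\to\infty$ has a subsequence with the following properties. There are an orthonormal basis $e,e^\perp$ of $\R^2$ and
a number $c\ne0$ such that
\[
\ph^i\to P(w):=c\,(w\cdot e^\perp)^k\ \text{ on }\BB_{\kappa/2},\qquad
\frac{F-F(q(\hat t_i),\hat t_i)}{\ell_i}\to w\cdot e\ \text{ on }\Sigma\times B_{\kappa/2}.
\]
Both limits are uniform. Moreover $\sup|a_0|\to0$.
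\end{prop}

\begin{proof}
We have $\ell_{i+1}=\ell_i/\Lambda$ and $|\hat t_{i+1}|\ge\Theta^{-2K}|\hat t_i|$. This gives $\alpha_1$. Lemma \ref{step}(ii) gives
$\sup|a_0|\to0$.

The index is nonincreasing, so it is eventually equal to a constant $k$. Since $M(\ph^i)$ is bounded below and $\ph^i(0)\to0$, we have
$k\ge1$. For $k'\ne k$, consider the ratios
\[
\rho_i=\frac{|\ph^i_{k'}|\kappa^{k'}}{|\ph^i_k|\kappa^k}\le1 .
\]
By Lemma \ref{step}(i), $\rho_{i+1}=\Lambda^{k-k'}\rho_i+o(1)$. A bounded sequence with this property tends to zero, both for
$k'>k$ and for $k'<k$. So $\ph^i$ subconverges on $\BB_{\kappa/2}$ to a nonzero real homogeneous polynomial $P$ of degree $k$.

Scale the charts by $\ell_i^{-1}$. The spheres shrink to points, and the charts converge in the Gromov--Hausdorff sense to a flat
disc. By \eqref{Feq} and \eqref{Fcentre}, the normalised functions $F$ have gradients of length $1+o(1)$ and Hessians of size
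$O(\ell_i)$. So they subconverge to a function which is affine on segments, and their gradient curves converge to unit speed lines
on which this function has slope $1$. Thus the limit is $w\cdot e$ for a unit vector $e$, and these lines have direction $e$.

Differentiating \eqref{selfsim} gives $\nabla F\cdot\nabla(|t|R)=|t|\,\partial_t(|t|R)$. The right hand side is bounded in the chart.
So $|t|R$ varies by $O(\ell_i)$ along each gradient curve. By \eqref{scal}, $P$ is constant in the direction $e$.
\end{proof}

\section{Behaviour of the flow next to the ray}\label{sec:next}

Follow the centres $q_j$ through the states of Proposition \ref{order}, and let $\xi L_i$ be the coordinate of $q_j(\hat t_i)$. For
fixed $i$ we can take $\xi\to0$ as $j\to\infty$. As long as $|\xi|\le\kappa/(8\Lambda)$, the centre stays in the continued chart, and
its position in the next state is $\Lambda\xi+o(1)$. This cannot go on until time $t_j$, since otherwise $r(p_j)\ge c|t_j|^{1/2}$.

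So there are indices $i(j)\to\infty$ such that $t_j^*:=\hat t_{i(j)}\le t_j$, and such that in this state the position $\xi_j$ of
$q_j$ satisfies $\kappa/(8\Lambda)\le|\xi_j|\le\kappa/4$. Apply Proposition \ref{order} to these states, and let $\xi_j\to\xi$.
By \eqref{Fcentre}, $\xi\cdot e=0$. Therefore
\begin{equation}\label{grad}
dP(\xi)\ \text{ is a nonzero multiple of }\ e^\perp .
\end{equation}
Put
\[
\tau_j^*=|t_j^*|,\qquad L_j^*=L_{i(j)},\qquad \lambda_j=\frac{\sqrt{\tau_j^*}}{L_j^*}=\frac{\tau_j^*}{\ell_{i(j)}} .
\]
Up to a constant, $\lambda_j$ is the gradient of the squared radius of the neck. We have
$\lambda_j\ge c(\tau_j^*)^{1-\alpha_1}$ and $|t_j|\le\tau_j^*$. So by \eqref{bad},
\begin{equation}\label{scales}
\tau_j^*=o(\lambda_j),\qquad \lambda_j=o\big((\tau_j^*)^{1/2}\big),\qquad r(p_j)=o(\lambda_j).
\end{equation}

\begin{prop}\label{linear}
Let $y_j$ be a far sequence, possibly indexed by a subsequence, with $t(y_j)\ge t_j^*$ and $r(y_j)=o(\lambda_j)$. Suppose that its
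centres at time $t_j^*$ are within distance $C(\tau_j^*)^{1/2}$ of $q_j(t_j^*)$. Then the following hold.
\begin{itemize}
\item[(a)] There are times $t_j^\flat$, with $t(y_j)-t_j^\flat$ comparable to $\lambda_j^2$, and points $\hat q_j$ within distance
$C\lambda_j$ of a centre of $y_j$ at time $t_j^\flat$, such that $|\Rm|\le C\lambda_j^{-2}$ along the worldline of $\hat q_j$ on
$[t_j^\flat,t(y_j)]$.
\item[(b)] At any self-similar scales $\rho_j=o(\lambda_j)$ in the splitting range, the limit is $\R^4$ or $S^3\times\R$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1: the entropy above the scale $\lambda_j$.}
The centre of $y_j$ at time $t_j^*$ is the centre of an $o(1)$-neck at scale $\hat\rho_j$, where
$\hat\rho_j^2=\tau_j^*(1+P(\xi))$. By Lemma \ref{persist} and (H4), the flows rescaled there subconverge to a quotient
$(\Sigma\times\R^2)/\mathcal G$ of the shrinking cylinder. Lemma \ref{capture} gives
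\begin{equation}\label{align}
t(y_j)=t_j^*+\hat\rho_j^2+o(\tau_j^*).
\end{equation}

We claim that no element of $\mathcal G$ reverses the orientation of $\R^2$. Suppose that one does. It is the limit of local
isometries $\iota_j$ of the charts with $\Phi\circ\iota_j=\Phi$. By path lifting, $\iota_j$ extends to
$\Sigma\times(L_j^*\xi_j+B_{cL_j^*})$, for a small fixed $c$. Its differential preserves the Ricci tensor, so it almost preserves the
product splitting. By continuity it reverses the orientation of the $\R^2$ factor everywhere.

After scaling by $1/L_j^*$, the $\iota_j$ therefore subconverge to an orientation reversing isometry of a disc about $\xi$, which fixes
$\xi$. They preserve $F$ and $R$, so the limit preserves $w\cdot e$ and $P$. By \eqref{grad} it is the identity. This contradiction
proves the claim.

The group $\mathcal G$ also preserves the function $h$ of Lemma \ref{split}(b). So it acts on $\R^2$ by translations. Since it acts
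freely and preserves orientation, a nontrivial element acts by a nonzero translation. Hence the blow-up of the quotient at its singular
time is $\Sigma\times\R^2$. By Lemma \ref{track} and (H3), if $\theta_j\to0$ slowly enough, then
\begin{equation}\label{upper}
\NN_{y_j}(\theta_j\hat\rho_j)\to N_c,\qquad \lambda_j=o(\theta_j\hat\rho_j).
\end{equation}

\smallskip\noindent{\bf Step 2: a state with a linear profile.}
We change the reference time from $0$ to $T=t(y_j)$. The equation \eqref{deturck} does not involve the reference time, so we keep the same
chart. The new variables satisfy $\tau'u'=\tau u-T$. The components $U_-$ change by bounded factors. By Lemma \ref{model}(a), applied to the
preceding step, $\tau u=\tau_j^*(P+o(1))$ and $U_-,U_0=o(1)$ on the last two unit intervals of $s$. These cover the last unit interval for the
new reference time.

Recentre at the centre of $y_j$, and restrict to a lens of relative size $b_1$, a small fixed number. By \eqref{align} we obtain a state with
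radius comparable to $L_j^*$, error $o(1)$ and profile
\[
\frac{P(\xi+b_1w)-P(\xi)}{1+P(\xi)}+o(1).
\]
By \eqref{grad}, if $b_1$ is small, this profile has index $1$ and its linear part is bounded away from zero. So the state is $K'$-admissible
for a fixed $K'$ and all large $j$.

\smallskip\noindent{\bf Step 3: following the linear profile.}
We first note the following fact. For every $\eta>0$ there is an $\om_*>0$ such that, if a state with reference time $t(y)$ is centred at a
centre of $y$, then
\begin{equation}\label{zero}
\om\le\om_*\ \text{ and }\ r(y)\le\om_*\sqrt\tau\quad\Longrightarrow\quad|\ph(0)|\le\eta .
\end{equation}
Indeed, along a sequence with $\om_*\to0$ the centres lie in $o(1)$-necks at scale $\sqrt{\tau(1+\ph(0))}$. So Lemmas \ref{persist} and
\ref{capture} force $\ph(0)\to0$. Fix $\eta$ small in terms of $\beta$, $\Lambda$ and $\ep$, and then fix a large constant $L_*$.

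Starting from Step 2, apply Lemma \ref{step} as long as the radius is at least $L_*$, and recentre at centres of $y_j$. Denote the data of
the $m$th state by $L^{(m)},\om^{(m)},\tau^{(m)},\ph^{(m)}$, with $\tau^{(m)}$ measured before rescaling. We check by induction that Lemma
\ref{step} applies.

For $m\ge1$, part (i) of that lemma gives $\ind\ph^{(m)}\le1$ and $M(\ph^{(m)})\ge c_0\kappa\ep/4$. By part (iv), the radii then decrease by a
factor between $2$ and $\Lambda$ at each step. So by part (ii),
\begin{equation}\label{sum}
\sum_m\om^{(m)}\le o(1)+C(\Lambda/L_*)^{1/4}.
\end{equation}
Put $\lambda^{(m)}=|\ph^{(m)}_1|\sqrt{\tau^{(m)}}/L^{(m)}$. The formulas for $\ph'$ and $L'$ give
\[
\lambda^{(m+1)}=\lambda^{(m)}\big(1+O(\Lambda\om^{(m)}/|\ph_1^{(m)}|)\big).
\]
As long as the index is $1$, the numbers $|\ph^{(m)}_1|$ are bounded above and below. So by \eqref{sum}, $\lambda^{(m)}$ stays comparable to
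$\lambda_j$, and $\sqrt{\tau^{(m)}}$ is comparable to $\lambda_jL^{(m)}$. In particular $r(y_j)=o(\sqrt{\tau^{(m)}})$, and \eqref{zero} gives
$|\ph^{(m)}(0)|\le\eta$. Hence the index is $1$, the state is $2$-admissible, and the induction continues.

The process stops at a state with radius in $[L_*/\Lambda,L_*)$. Let $t_j^\flat$ be its time. Then $\tau=t(y_j)-t_j^\flat$ is comparable to
$\lambda_j^2$. Its profile is real on the real points, is at most $\eta$ at $0$, and has linear part of size at least $c(\beta)\ep$. So by
\eqref{cauchy} there is a real $w$, $|w|\le\kappa$, with $\ph(w)\ge c_1(\beta)\ep$.

Let $\hat q_j$ be a point of the chart over this $w$. If $L_*$ is large, it is the centre of a $\delta$-neck, with $\delta$ as small as we
wish, at a scale whose square is at least $(1+c_1\ep)\tau$. Lemma \ref{persist} now gives (a). Also, by \eqref{scal},
\begin{equation}\label{fat}
\tau R(\hat q_j,t_j^\flat)\le1-c_1\ep/2 .
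\end{equation}

\smallskip\noindent{\bf Step 4: proof of (b).}
By Lemma \ref{split}(c), any other limit has entropy at most $N_c$. Suppose that such a limit occurs. By \eqref{upper} and monotonicity,
$\NN_{y_j}\to N_c$ at all scales between $\rho_j$ and $\theta_j\hat\rho_j$. So the scales $\lambda_j$ are self-similar, with limit
$S^2\times\R^2$. In this limit $\tau R\equiv1$, which contradicts \eqref{fat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{scales}, Proposition \ref{linear} applies to $p_j$. If $\theta_j\to0$ slowly enough, the scales $\theta_j\lambda_j$ are self-similar
and in the splitting range. The limit is not flat, by (H2) and because $r(p_j)=o(\lambda_j)$. So it is $S^3\times\R$.

Hence the hypothesis of Lemma \ref{round} holds for $p_j$ at the scales $\theta\lambda_j$, for some fixed $\theta>0$. We conclude that the flows
$\lambda_j^{-2}g(t_j+\lambda_j^2s)$, based at centres of $p_j$, subconverge on an interval $(s_-,0)$ to $Y\times\R$. Here $Y$ is closed, and
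$\min_YR\to\infty$ as $s\to0$.

\smallskip\noindent{\bf Claim: $s_-=-\infty$.}
Suppose not. Then there are points $y^m$ of the limit, at times $s_m\searrow s_-$, with $r_m:=|\Rm|(y^m)^{-1/2}\to0$. Let $y^m_j$ be points of
our flow which converge to $y^m$. For fixed $m$ they lie within distance $O(\lambda_j)$ of centres of $p_j$. By the monotonicity of the
$W_1$-distance, their centres at time $t_j^*$ are within $C(\tau_j^*)^{1/2}$ of $q_j(t_j^*)$ for large $j$, with $C$ independent of $m$. So
Proposition \ref{linear} applies to $y^m_{j(m)}$ whenever $j(m)\to\infty$ fast enough.

We may assume that $n_m(\theta)=\lim_j\NN_{y^m_j}(\theta\lambda_j)$ exists for all $m$ and $\theta$. These functions are monotone and uniformly
bounded. By the pigeonhole principle there are $A_m\to\infty$ and $\theta_m$ with
\[
A_m^2r_m\le\theta_m\le A_m^{-2},\qquad n_m(\theta_m/A_m)-n_m(A_m\theta_m)\to0 .
\]
If $j(m)\to\infty$ fast enough, the scales $\theta_m\lambda_{j(m)}$ are self-similar for $y^m_{j(m)}$ and in the splitting range. The limit is
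not flat by (H2), so it is $S^3\times\R$ by Proposition \ref{linear}(b). Therefore we can fix an $m$, with $s_m+\theta_m^2<0$, such that the
hypothesis of Lemma \ref{round} holds for $y_j^m$ at the scales $\theta_m\lambda_j$, along a subsequence.

That lemma gives a limit $Y'\times\R$, which contains the centres of $y_j^m$ at all times just before $s_m$. It becomes singular at a time in
$[s_m,s_m+\theta_m^2]$. By Lemma \ref{track}, these centres also lie in $Y\times\R$. Both limits are complete and connected, so they coincide.
But $Y$ is smooth until time $0$. This contradiction proves the claim.

\smallskip
The rescaled times $t_j^\flat$ of Proposition \ref{linear}(a) subconverge to a time in $(-\infty,0)$. By the claim and Lemma \ref{round}(iii),
the points $\hat q_j$ subconverge to a point of $Y\times\R$. The curvature stays bounded along its worldline up to time $0$. This is impossible,
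since $\min_YR\to\infty$. So no sequence as in \eqref{bad} exists, and the theorem is proved.
\end{proof}

\appendix
\section{Holomorphic continuation of necks}\label{app}

\begin{proof}[Proof of Lemma \ref{hol}]
We first prove (a). Let $\eta>0$ be small in terms of $\ep_1$. We will take $A\ge4/\beta$ large and $\ep_2\le\eta$ small in terms of $\eta$.
Let $\bar g=\tau\gamma+|dx|^2$.

\smallskip\noindent{\bf Step 1: the real solution.}
By Cauchy's estimates and interior estimates for \eqref{deturck}, $U(\cdot,0)$ is $O(\ep_2)$ in every $C^k$ on $B_{L-A/8}$. So by Lemma
\ref{persist}, the Ricci flow $\tilde g=\Phi_0^*g(t)$ is $\eta$-close to $\bar g$ in $C^8$ on $\Sigma\times B_{L-A/4}$, for $s\in[0,1]$. Here
$\Phi_0$ is the chart at $s=0$.

Let $\chi$ be a cut-off with bounded derivatives, supported in $B_{L-A/4}$ and equal to $1$ on $B_{L-A/4-1}$. Put
$\hat g=\bar g+\chi(\tilde g-\bar g)$ on $\Sigma\times\R^2$. Consider the equation
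\[
\partial_t\phi=-W(\phi_*\hat g)\circ\phi,\qquad \phi|_{s=0}=\mathrm{id}.
\]
It is a quasilinear second order system for the map $\phi$. At $(\phi,\hat g)=(\mathrm{id},\bar g)$ its linearisation is
\[
\partial_tZ=\Delta Z+\Ric(Z)+2\nabla_\Sigma\operatorname{div}_\Sigma Z,
\]
which is strongly parabolic. By Schauder estimates and the contraction principle, there is a smooth solution for $s\in[0,1]$. It consists of
diffeomorphisms which are $C\eta$-close to the identity in $C^6$.

The metrics $\phi_*\hat g$ solve \eqref{deturck} up to a source term. This term has size $C\eta$ and is supported where
$\big||x|-(L-A/4)\big|\le2$. Inside this annulus, $\Phi_0\circ\phi^{-1}$ is the required neck chart, and worldlines move by at most $C\eta$.
Let $U$ now denote the components of $\phi_*\hat g$, on all of $\Sigma\times\R^2$.

\smallskip\noindent{\bf Step 2: complex shifts.}
Let $\psi$ be the mollification at unit scale of $\beta(L-3A/4-|x|)_+$. Its derivatives of orders $1$ to $4$ are $O(\beta)$, and it vanishes near
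the support of the source term. For real $\sigma$ with $|\sigma|<1$, put
\[
U^\sigma(\cdot,x,s)=U(\cdot,x+\sigma\psi(x),s),
\]
where we substitute in the components. Then $U^\sigma$ solves the same equation as $U$, with the same source term, except that $\partial_x$ is
replaced by $(1+\nabla\psi\otimes\sigma)^{-1}\partial_x$.

This equation makes sense for $\sigma\in\BB_1$, and it depends holomorphically on $\sigma$. Its linear part differs from \eqref{lin} by an
operator of norm $O(\beta)$ from $C^{2,1/2}$ to $C^{0,1/2}$. We fix $\beta$ so small that the linear initial value problem on
$\Sigma\times\R^2\times[0,1]$ is invertible, with a bound independent of $\sigma$, $L$ and $A$. This choice does not depend on $\ep_1$.

For $x$ in the support of $\psi$, the ball $x+\BB_{\psi(x)+1}$ lies in $D_L$. So by hypothesis and Cauchy's estimates, the initial values
$U^\sigma(\cdot,\cdot,0)$ extend holomorphically to $\sigma\in\BB_1$, with $C^{2,1/2}$ norm $O(\eta)$. The contraction principle gives a unique
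small solution. It is holomorphic in $\sigma$ and has norm $O(\eta)$. For real $\sigma$ it equals $U^\sigma$, by uniqueness.

Evaluating this solution at a fixed $x$ extends $U$ holomorphically to $x+\BB_{\psi(x)}$, with $\|U\|_1\le C\eta\le\ep_1$. If two such balls meet,
their intersection is connected and contains an open subset of $\R^2$. So the extensions agree. The balls cover $D_{L-A}$, and \eqref{eq} holds
there by the identity theorem. This proves (a).

\smallskip\noindent{\bf Step 3: proof of (b).}
Carry out Step 1 for $s\in[-2,0]$, with $L+A$ in place of $L$, starting from the given neck. In Step 2 use the shift $x+\sigma\chi_1(s)\psi(x)$,
where $0\le\chi_1\le1$, $\chi_1(-2)=0$, and $\chi_1=1$ on $[-1,0]$. The initial values are then independent of $\sigma$.

The equation acquires a linear first order term, with coefficients bounded in terms of $L+A$. So the linear problem is still invertible, with a
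bound which now depends on $L+A$. If $\eta$ is small in terms of this bound and $\ep_1$, and $\delta$ is small in terms of $\eta$, then the
contraction argument applies as before.
\end{proof}

\end{document}
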